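\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\Cograph}{Cograph}
\DeclareMathOperator{\Tam}{Tam}
\DeclareMathOperator{\Dyck}{Dyck}
\newcommand{\op}{\mathrm{op}}
\newcommand{\calA}{\mathcal A}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calY}{\mathcal Y}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bO}{\mathbf O}
\newcommand{\sW}{\mathsf W}
\newcommand{\sE}{\mathsf E}
\newcommand{\sN}{\mathsf N}
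\newcommand{\sS}{\mathsf S}
\newcommand{\Serre}{\mathbb S}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title[Derived equivalences of Tamari and Dyck lattices]
{Bisets for posets and derived equivalences of Tamari and Dyck lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Chapoton's conjecture that the Tamari lattice and the lattice of Dyck paths have derived equivalent incidence algebras. More generally, we show that the lattice of maximal fillings of any moon polyomino is derived equivalent, over every commutative ring, to an interval in Young's lattice determined by the row lengths. This includes the $\nu$-Tamari and alt $\nu$-Tamari lattices. It follows that all these lattices are derived equivalent to their opposites, and that the lattices of Dyck paths are fractionally Calabi--Yau. The proof describes the lattices as iterated cographs of bisets between posets, and moves these bisets along strings of adjoint maps.
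\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We show that the Tamari lattice $\Tam_n$ and the lattice $\Dyck_n$ of Dyck paths have equivalent derived categories of representations. The first consists of the binary trees with $n$ nodes, ordered by rotation. The second consists of the Dyck paths with $2n$ steps, one path being smaller than another if it lies below it. Both are counted by the Catalan numbers, but $\Dyck_n$ is distributive, while $\Tam_n$ is not even graded when $n\ge 3$. Their derived equivalence was conjectured by Chapoton \cite{Cha2}; see also \cite{Cha3}. We know of no earlier proof.

Much is known about the Tamari side. Chapoton showed that its Coxeter transformation has finite order \cite{Cha1}, and Rognerud showed that its derived category is fractionally Calabi--Yau \cite{Rog}. Ladkani introduced an operation on posets, the flip-flop, that preserves the derived category, and used it to show that the posets of cluster tilting objects for the different orientations of a Dynkin diagram are derived equivalent \cite{Lad1,Lad2}. The Tamari lattice is one of these. Among distributive lattices, the partitions that fit in a rectangle were treated by Y\i ld\i r\i m \cite{Yil} and Gottesman \cite{Got}.

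There are also families of lattices that contain both $\Tam_n$ and $\Dyck_n$. These are the alt-Tamari lattices of Chenevi\`ere \cite{Che}, the alt $\nu$-Tamari lattices of Ceballos and Chenevi\`ere \cite{CC}, and the cross-Tamari lattices of von Bell and Ceballos \cite{BC}. The last family contains the others. Its members are the lattices of maximal fillings of moon polyominoes, considered earlier as posets by Rubey \cite{Rub}. The number of maximal fillings is known to depend only on the lengths of the rows \cite{Jon,Rub}. We prove that the derived category depends only on these lengths as well, over any commutative ring. This is Theorem~\ref{moon-theorem}, and Chapoton's conjecture is Corollary~\ref{Chapoton-corollary}. The conjecture has versions for the other root systems, which we do not address.

We use the language of Webb's treatment of bisets for finite categories \cite{Web}, from which we recall two things. A biset between two categories may be regarded as a larger category, its cograph. Also, the biset obtained from a functor is always representable on one side, and is representable on the other side when the functor has a suitable adjoint. Each time a biset is representable on both sides it can be described by a new functor, and its cograph can be turned over once more. The lattices above are iterated cographs in which this can be done many times, and the number of turns available is exactly the number needed to pass from one lattice to another.

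In Section 2 we recall bisets and cographs in the case of posets. Section 3 introduces marked posets and four operations on them, from which all our lattices are built. Each marked poset gives a simplicial poset whose faces and degeneracies form strings of adjoints. Such strings are the basic structure in Dyckerhoff's categorified Dold--Kan correspondence \cite{Dyc}. That work, and the description of higher Auslander algebras by arcs in a disk \cite{DJL}, suggested the form of our induction, although we use no results from either.

Sections 4 and 5 contain the homological tools. They are standard, and go back to Bondal and Kapranov \cite{BK} and Rickard \cite{Ric1}, but we give proofs in the form we need. The new argument is in Section 6, and particularly in Proposition~\ref{east-proposition}, where one semiorthogonal decomposition is mutated $2k-1$ times at the $k$th stage of an induction. In Section 7 we identify the lattices and draw the conclusions.

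Throughout, $R$ is a commutative ring, posets are finite, and maps between posets preserve the order. A poset is regarded as a category with one morphism $x\to y$ whenever $x\le y$. We write $f\dashv g$ when $f$ is left adjoint to $g$. A set of objects \textit{generates} a triangulated category if no proper thick subcategory contains it.

\section{Bisets for posets}

We follow the conventions of \cite[Sections 3--5]{Web}.

\begin{definition}
Let $P$ and $Q$ be posets. A \textit{$(P,Q)$-biset} is a functor $\Omega$ from $P\times Q^\op$ to finite sets. We call it \textit{thin} if each of its values has at most one element. The \textit{cograph} of a thin biset is the poset $\Cograph(\Omega)$ on the set $Q\sqcup P$ that has the given orders on $Q$ and $P$, together with the relations $q<p$ for which $\Omega(p,q)\ne\emptyset$.
\end{definition}

A map $f:Q\to P$ determines two thin bisets,
$$
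\Omega_f(p,q)=\Hom_P(f(q),p)\qquad\hbox{and}\qquad \Omega^f(q,p)=\Hom_P(p,f(q)).
$$
The first is a $(P,Q)$-biset, representable on the left, and its cograph has $Q$ placed below $P$. The second is a $(Q,P)$-biset, representable on the right, and its cograph has $Q$ placed above $P$. For a map $g:P\to Q$ we have $f\dashv g$ if and only if $\Omega_f\cong\Omega^g$. In this case the biset is representable on both sides.

\begin{example}
\label{flip-flop-example}
The posets $\Cograph(\Omega^f)$ and $\Cograph(\Omega_f)$ are related by a flip-flop in the sense of Ladkani, and so they are derived equivalent \cite{Lad1}. Suppose that $f\dashv g\dashv h$. Then $\Omega_f\cong\Omega^g$ and $\Omega_g\cong\Omega^h$, so we may continue. The cographs of
$$
\Omega^f,\qquad \Omega_f\cong\Omega^g,\qquad \Omega_g\cong\Omega^h,\qquad \Omega_h
$$
are all derived equivalent. Note that the first and last are glued along different maps $Q\to P$.
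\end{example}

We will need this process for iterated cographs. There the intermediate stages are no longer given by maps of posets, and this is why we work in the derived category from Section 4 onwards.

\section{Marked posets}

\begin{definition}
A \textit{marked poset} $\bM$ consists of a poset $B$, called its \textit{base}, a finite chain $C$, and a subset $A(b)\subseteq C$ for each $b\in B$. No relation is required between the different subsets. For $k\ge 0$ we put
$$
M_k=\{(b;x_1,\ldots,x_k)\bigm| b\in B,\ x_i\in A(b),\ x_1\le\cdots\le x_k\},
$$
ordered as a subposet of $B\times C^k$. Thus $M_0=B$. For $1\le i\le k$ the map $d_i:M_k\to M_{k-1}$ deletes $x_i$, and for $1\le i\le k-1$ the map $s_i:M_{k-1}\to M_k$ repeats $x_i$.
\end{definition}

\begin{lemma}
\label{string-lemma}
The maps between $M_k$ and $M_{k-1}$ satisfy
$$
d_1\dashv s_1\dashv d_2\dashv s_2\dashv\cdots\dashv s_{k-1}\dashv d_k.
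$$
\end{lemma}

\begin{proof}
Let $x\in M_{k-1}$ and $y\in M_k$. The inequality $y\le s_ix$ consists of the conditions for $d_iy\le x$ together with $y_i\le x_i$. This extra condition follows from $y_i\le y_{i+1}\le x_i$. Similarly, $s_ix\le y$ consists of the conditions for $x\le d_{i+1}y$ together with $x_i\le y_{i+1}$, which follows from $x_i\le y_i\le y_{i+1}$.
\end{proof}

The following operations are named after points of the compass, for reasons that will appear in Section 7.

\begin{definition}
Given a marked poset $\bM$ we define four others.
\begin{enumerate}
\item $\sW\bM$ has base $B$. Its chain is $C$ with a new least element $c$ adjoined, and its subsets are $A(b)\cup\{c\}$.
\item $\sE\bM$ is defined in the same way, with $c$ a new greatest element.
\item $\sN\bM$ has base $M_1$ and chain $C$. Its subset at $(b;x)$ is $\{j\in A(b)\mid j\ge x\}$.
\item $\sS\bM$ has base $M_1$ and chain $C$. Its subset at $(b;x)$ is $\{j\in A(b)\mid j\le x\}$.
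\end{enumerate}
We call $\sW$ and $\sE$ \textit{column operations}, and $\sN$ and $\sS$ \textit{row operations}. Two words in these letters have the \textit{same pattern} if they have the same length and their column operations occur in the same positions.
\end{definition}

We write $\beta_k$ for the inclusion of $M_k$ in $(\sW\bM)_k$ or in $(\sE\bM)_k$. These inclusions commute with the maps $d_i$, and $\beta_0$ is the identity. For $k\ge 1$ we also have embeddings
$$
\begin{aligned}
\alpha_k&:(\sW\bM)_{k-1}\to(\sW\bM)_k, &\quad (b;x_1,\ldots,x_{k-1})&\mapsto(b;c,x_1,\ldots,x_{k-1}),\\
\gamma_k&:(\sE\bM)_{k-1}\to(\sE\bM)_k, &\quad (b;x_1,\ldots,x_{k-1})&\mapsto(b;x_1,\ldots,x_{k-1},c).
\end{aligned}
$$

\begin{proposition}
\label{operations-proposition}
Let $\bM$ be a marked poset.
\begin{enumerate}
\item There are isomorphisms $(\sN\bM)_k\cong M_{k+1}$ under which $d_i$ corresponds to $d_{i+1}$, and isomorphisms $(\sS\bM)_k\cong M_{k+1}$ under which $d_i$ corresponds to $d_i$.
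\item For $k\ge1$ we have $\alpha_k\dashv d_1$. The embeddings $\alpha_k,\beta_k$ identify $(\sW\bM)_k$ with $\Cograph(\Omega^f)$, where $f=\beta_{k-1}d_1:M_k\to(\sW\bM)_{k-1}$.
\item For $k\ge 1$ we have $d_k\dashv\gamma_k$. The embeddings $\beta_k,\gamma_k$ identify $(\sE\bM)_k$ with $\Cograph(\Omega_g)$, where $g=\beta_{k-1}d_k:M_k\to(\sE\bM)_{k-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Send $((b;x);y_1,\ldots,y_k)$ to $(b;x,y_1,\ldots,y_k)$ in the first case and to $(b;y_1,\ldots,y_k,x)$ in the second.

(2) Because $c$ is least, $\alpha_kx\le y$ if and only if $x\le d_1y$. An element of $(\sW\bM)_k$ lies in the image of $\alpha_k$ if its first entry is $c$, and in the image of $\beta_k$ otherwise. No element of the second kind lies below one of the first kind. Finally, $\alpha_kx\le\beta_ky$ if and only if $x\le d_1\beta_ky=\beta_{k-1}d_1y$.

(3) is proved in the same way, using the last entry.
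\end{proof}

\begin{example}
Take $B=C=\{0<1\}$, with $A(0)=\{0,1\}$ and $A(1)=\{1\}$. Then $(\sW\bM)_1$ is the pentagon $\Tam_3$, while $(\sE\bM)_1$ is a square with an extra element below it, namely $\Dyck_3^\op$. They are the two cographs of the single map $d_1:M_1\to B$, and so they differ by a flip-flop. When $k\ge2$ the maps $f$ and $g$ in the proposition have different targets, and they delete different entries.
\end{example}

\section{Adjoints of functors obtained from bisets}

For a poset $P$ we write $RP$ both for its $R$-linearization as a category and for its incidence algebra. Modules are right modules, that is, contravariant functors from $P$ to $R$-modules. The projective module $h_x=R\Hom_P(-,x)$ has $\Hom(h_x,h_y)=R\Hom_P(x,y)$. We let $\perf(P)$ be the category of perfect complexes, which is the thick subcategory of the derived category generated by the $h_x$.

A complex of $RP$-modules $U$ is perfect if and only if each value $U(x)$ is perfect over $R$. To see the less obvious direction, let $I$ be a lower set outside which $U$ is acyclic, and take $x$ maximal in $I$. The cone of $U(x)\otimes_Rh_x\to U$ is acyclic outside $I-\{x\}$, and we apply induction.

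\begin{definition}
A functor $\perf(Q)\to\perf(P)$ is \textit{standard} if it is isomorphic to $-\otimes^L_{RQ}K$, where $K$ is a complex of $(RQ,RP)$-bimodules whose values are perfect over $R$.
\end{definition}

Composites and shifts of standard functors are standard. A map $f:Q\to P$ gives the standard functor $-\otimes^L_{RQ}R\Omega^f$, which sends $h_q$ to $h_{f(q)}$. We denote this functor by $f$ as well. The construction preserves composites, and it sends inequalities between maps to natural transformations, so it preserves adjunctions. Embeddings of posets give fully faithful functors.

We write $\Serre$ for the standard functor $-\otimes^L_{RP}\Hom_R(RP,R)$ on any of the categories $\perf(P)$. When $R$ is a field it is the Serre functor.

\begin{proposition}
\label{adjoints-proposition}
The functor $\Serre$ is an equivalence. Every standard functor $F$ belongs to a string of standard functors
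$$
\cdots\dashv F^{(-1)}\dashv F^{(0)}=F\dashv F^{(1)}\dashv F^{(2)}\dashv\cdots
$$
and $F^{(n+2)}\cong\Serre F^{(n)}\Serre^{-1}$ for all $n\in\ZZ$. In particular $(GF)^{(2m)}\cong G^{(2m)}F^{(2m)}$.
\end{proposition}

\begin{proof}
Write $(-)^*=\RHom_R(-,R)$. For perfect $U$ and $V$ there is a natural isomorphism $\RHom(V,\Serre U)\cong\RHom(U,V)^*$, as we see by reducing to $U=h_x$. The module $\Serre h_x$ has value $R$ at the elements $\ge x$ and is zero elsewhere. Thus $\RHom(\Serre h_x,\Serre h_y)\cong(\Serre h_x)(y)^*$ is $R$ if $x\le y$, generated by the image of $x\to y$, and is zero otherwise. This shows that $\Serre$ is fully faithful. By descending induction on $x$, the image of $\Serre$ contains the module that is $R$ at $x$ and zero elsewhere. These modules generate, so $\Serre$ is an equivalence.

If $F=-\otimes^L_{RQ}K$ then $K$ is perfect over $RP$. The right adjoint $G=\RHom_{RP}(K,-)$ is therefore the tensor product with $\RHom_{RP}(K,RP)$, and is standard. In particular $\Serre^{-1}$ is standard. Now
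$$
\RHom(V,\Serre FU)\cong\RHom(FU,V)^*\cong\RHom(U,GV)^*\cong\RHom(GV,\Serre U),
$$
so that $F\dashv G\dashv\Serre F\Serre^{-1}$. Conjugating these two adjunctions by all powers of $\Serre$ gives the string.
\end{proof}

\begin{definition}
Let $\calA,\calB,\calC$ be categories of perfect complexes on posets. A \textit{semiorthogonal pair} $(\alpha,\beta)$ in $\calC$ consists of fully faithful standard functors $\alpha:\calA\to\calC$ and $\beta:\calB\to\calC$ whose images together generate $\calC$, such that $\Hom(\beta b,\alpha a)=0$ for all $a\in\calA$ and $b\in\calB$. Its \textit{gluing functor} is $F=\alpha^{(1)}\beta$, so that $\Hom(\alpha a,\beta b)\cong\Hom(a,Fb)$.
\end{definition}

The next result is the mutation of \cite{BK}, carried out $2m+1$ times. It takes the place of Example~\ref{flip-flop-example}.

\begin{proposition}
\label{mutation-proposition}
Let $(\alpha,\beta)$ be a semiorthogonal pair with gluing functor $F$, and let $m\in\ZZ$. Then $(\beta^{(2m+2)},\alpha^{(2m)})$ is a semiorthogonal pair, and there is an isomorphism
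$$
\Hom(\beta^{(2m+2)}b,\alpha^{(2m)}a)\cong\Hom(F^{(2m)}b[1],a)
$$
natural in $a$ and $b$.
\end{proposition}

\begin{proof}
By Proposition~\ref{adjoints-proposition}, $(\alpha^{(2m)},\beta^{(2m)})$ is obtained from $(\alpha,\beta)$ by conjugating with $\Serre^m$. It is thus a semiorthogonal pair with gluing functor $F^{(2m)}$, and we may assume that $m=0$. For the same reason $\beta^{(2)}$ is fully faithful.

We have $\beta^{(1)}\alpha=0$, so $\Hom(\alpha a,\beta^{(2)}b)\cong\Hom(\beta^{(1)}\alpha a,b)=0$. Furthermore, every object $u$ with $\beta^{(1)}u=0$ lies in the essential image of $\alpha$. This is because the cone of $\alpha\alpha^{(1)}u\to u$ is killed by both $\alpha^{(1)}$ and $\beta^{(1)}$, so it receives no non-zero morphisms from the generators and must be zero.

For any $u\in\calC$ the unit $u\to\beta^{(2)}\beta^{(1)}u$ becomes an isomorphism on applying $\beta^{(1)}$. Its fiber therefore has the form $\alpha a$. Applying $\alpha^{(1)}$, which kills the image of $\beta^{(2)}$, identifies $a$ with $\alpha^{(1)}u$. We obtain a triangle
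$$
\alpha\alpha^{(1)}u\to u\to\beta^{(2)}\beta^{(1)}u\to\alpha\alpha^{(1)}u[1].
$$
It is natural in $u$, because there are no non-zero morphisms from the image of $\alpha$ to the image of $\beta^{(2)}$. It shows that these two images generate $\calC$.

Taking $u=\beta b$ gives a natural triangle $\alpha Fb\to\beta b\to\beta^{(2)}b\to\alpha Fb[1]$. The functor $\Hom(-,\alpha a)$ vanishes on all shifts of $\beta b$, so the last morphism induces the required isomorphism.
\end{proof}

\section{Tilting families}

\begin{definition}
A \textit{tilting family of shape $Q$} in $\calC=\perf(P)$ is a fully faithful $R$-linear functor $T:RQ\to\calC$ whose values generate $\calC$, such that $\Hom(Tx,Ty[i])=0$ whenever $i\ne0$. We say that $P$ and $Q$ are \textit{derived equivalent over $R$} if there is an $R$-linear triangle equivalence between the derived categories of $RP$ and $RQ$.
\end{definition}

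If $T$ is a tilting family then $\bigoplus_xTx$ is a tilting complex with endomorphism algebra $RQ$. Rickard's theorem \cite{Ric1,Ric2} says that a tilting complex over an $R$-algebra, with both this algebra and the endomorphism algebra projective over $R$, induces an $R$-linear equivalence between their derived categories. Thus $P$ and $Q$ are derived equivalent over $R$.

We need two properties of tilting families. The first says that they detect adjoints.

\begin{lemma}
\label{detection-lemma}
Let $T$ and $T'$ be tilting families of shapes $Q$ and $Q'$ in $\calC$ and $\calC'$. Let $F:\calC\to\calC'$ be standard, let $f:Q\to Q'$ be a map, and suppose that $FT\cong T'f$.
\begin{enumerate}
\item If $f\dashv g$ then $F^{(1)}T'\cong Tg$.
\item If $e\dashv f$ then $F^{(-1)}T'\cong Te$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The inequality $fgy\le y$ gives a morphism $FTgy\cong T'fgy\to T'y$. Its adjoint $\theta_y:Tgy\to F^{(1)}T'y$ is natural in $y$. Composition with $\theta_y$ gives maps
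$$
\Hom(Tx,Tgy[i])\to\Hom(Tx,F^{(1)}T'y[i])\cong\Hom(T'fx,T'y[i]).
$$
Both sides are zero unless $i=0$ and $x\le gy$, the latter being equivalent to $fx\le y$. In that case both sides are free of rank 1, and $T(x\to gy)$ is sent to $T'(fx\to y)$. These maps are thus isomorphisms. Because the $Tx$ generate, the cone of $\theta_y$ is zero.

(2) The inequality $y\le fey$ gives a natural morphism $F^{(-1)}T'y\to Tey$, and we apply the same argument with the functors $\Hom(-,Tx[i])$.
\end{proof}

The second property says that tilting families may be glued along a biset.

\begin{lemma}
\label{gluing-lemma}
Let $(\alpha,\beta)$ be a semiorthogonal pair in $\calC$, and let $T$ and $T'$ be tilting families of shapes $Q$ and $Q'$ in $\calA$ and $\calB$. Let $\Omega$ be a thin $(Q',Q)$-biset. Suppose that $\Hom(\alpha Tx,\beta T'y[i])$ is zero for $i\ne0$, and that for $i=0$ it is isomorphic to $R\Omega(y,x)$, naturally in $x$ and $y$. Then $\alpha T$ and $\beta T'$ extend to a tilting family of shape $\Cograph(\Omega)$ in $\calC$.
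\end{lemma}

\begin{proof}
We use the given isomorphisms to define the extension on morphisms from $Q$ to $Q'$. No two of these morphisms can be composed, so naturality is all that is needed to obtain a functor. The conditions for a tilting family hold within $Q$ and within $Q'$ because $\alpha$ and $\beta$ are fully faithful. They hold from $Q$ to $Q'$ by hypothesis, and from $Q'$ to $Q$ by semiorthogonality. The values generate because the images of $\alpha$ and $\beta$ do.
\end{proof}

\section{Realizing one marked poset in another}

A derived equivalence between the bases of two marked posets is not enough information to survive the four operations. We will carry along equivalences for all the posets $M_k$, compatible with one face map.

In the formulas of this section, a map written to the right of a tilting family is a map of posets. A map written to the left of it is the corresponding standard functor.

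\begin{definition}
A \textit{realization} of a marked poset $\bN$ in a marked poset $\bM$ is a sequence of tilting families $T_k$ of shape $N_k$ in $\perf(M_k)$, for $k\ge0$, such that $d_1T_k\cong T_{k-1}d_1$ for all $k\ge1$.
\end{definition}

Every marked poset is realized in itself, by $x\mapsto h_x$.

\begin{lemma}
\label{realization-lemma}
Let $T_k$ be tilting families of shape $N_k$ in $\perf(M_k)$.
\begin{enumerate}
\item If they form a realization, then $d_iT_k\cong T_{k-1}d_i$ for $1\le i\le k$.
\item If there is an integer $m$ such that $d_1^{(2m)}T_k\cong T_{k-1}d_1$ for all $k\ge1$, then the families $\Serre^{-m}T_k$ form a realization.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Lemma~\ref{detection-lemma}(1) repeatedly along the strings of Lemma~\ref{string-lemma} for $\bM$ and $\bN$.

(2) We have $d_1\Serre^{-m}T_k\cong\Serre^{-m}d_1^{(2m)}T_k\cong\Serre^{-m}T_{k-1}d_1$.
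\end{proof}

For the next three results we fix a realization $(T_k)$ of $\bN$ in $\bM$.

\begin{proposition}
\label{row-proposition}
Both $\sS\bN$ and $\sN\bN$ can be realized in $\sS\bM$.
\end{proposition}

\begin{proof}
We use the families $T_{k+1}$ and the identifications of Proposition~\ref{operations-proposition}(1). These families are a realization of $\sS\bN$ as they stand. The first face map of $\sN\bN$ is $d_2$, and for $k\ge1$ we have
$$
d_1^{(2)}T_{k+1}\cong d_2T_{k+1}\cong T_kd_2
$$
by Lemmas~\ref{string-lemma} and \ref{realization-lemma}(1). Now Lemma~\ref{realization-lemma}(2) applies with $m=1$.
\end{proof}

We turn to the column operations, and put $\calC_k=\perf((\sW\bM)_k)$. By Proposition~\ref{operations-proposition}(2), for each $k\ge 1$ the functors
$$
\alpha_k:\calC_{k-1}\to\calC_k\qquad\hbox{and}\qquad\beta_k:\perf(M_k)\to\calC_k
$$
form a semiorthogonal pair, with $\alpha_k^{(1)}\cong d_1$. Its gluing functor is $F_k\cong\beta_{k-1}d_1$. By Proposition~\ref{adjoints-proposition} and Lemma~\ref{string-lemma} we have
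\begin{equation}
\label{key-equation}
F_k^{(2k-2)}\cong\beta_{k-1}^{(2k-2)}d_1^{(2k-2)}\cong\beta_{k-1}^{(2k-2)}d_k.
\end{equation}

\begin{proposition}
\label{west-proposition}
The marked poset $\sW\bN$ can be realized in $\sW\bM$.
\end{proposition}

\begin{proof}
We construct tilting families $U_k$ of shape $(\sW\bN)_k$ in $\calC_k$ such that
$$
U_k\beta_k=\beta_kT_k\qquad\hbox{and, for $k\ge1$,}\qquad U_k\alpha_k=\alpha_kU_{k-1}.
$$
We start with $U_0=T_0$. Given $U_{k-1}$, we have
$$
F_kT_k\cong\beta_{k-1}T_{k-1}d_1=U_{k-1}\beta_{k-1}d_1,
$$
so that there are natural isomorphisms
$$
\Hom(\alpha_kU_{k-1}x,\beta_kT_ky[i])\cong\Hom(U_{k-1}x,U_{k-1}\beta_{k-1}d_1y[i]).
$$
The right side is zero for $i\ne0$, and for $i=0$ it is $R\Omega^f(y,x)$ with $f=\beta_{k-1}d_1$. Lemma~\ref{gluing-lemma} and Proposition~\ref{operations-proposition}(2) now provide $U_k$.

Since $\alpha_k\dashv d_1$, applying Lemma~\ref{detection-lemma}(1) to $\alpha_kU_{k-1}=U_k\alpha_k$ gives $d_1U_k\cong U_{k-1}d_1$.
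\end{proof}

We come to the main step. The exponent $2k-2$ in (\ref{key-equation}) increases by 2 with each value of $k$, and the final mutation in Proposition~\ref{mutation-proposition} raises the exponent of $\beta_k$ by just this amount.

\begin{proposition}
\label{east-proposition}
The marked poset $\sE\bN$ can be realized in $\sW\bM$.
\end{proposition}

\begin{proof}
We construct tilting families $V_k$ of shape $(\sE\bN)_k$ in $\calC_k$ such that
\begin{equation}
\label{east-equation}
V_k\beta_k=\beta_k^{(2k)}T_k[-k]\qquad\hbox{and, for $k\ge1$,}\qquad V_k\gamma_k=\alpha_k^{(2k-2)}V_{k-1}.
\end{equation}
We start with $V_0=T_0$. Suppose that $k\ge1$ and that $V_{k-1}$ has been constructed. By Proposition~\ref{mutation-proposition} with $m=k-1$, the functors $\beta_k^{(2k)}[-k]$ and $\alpha_k^{(2k-2)}$, in this order, form a semiorthogonal pair in $\calC_k$. The same proposition gives isomorphisms
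$$
\Hom(\beta_k^{(2k)}T_ky[-k],\ \alpha_k^{(2k-2)}V_{k-1}x[i])\cong\Hom(F_k^{(2k-2)}T_ky[1-k],\ V_{k-1}x[i]),
$$
natural in $y\in N_k$ and $x\in(\sE\bN)_{k-1}$. Using (\ref{key-equation}), then Lemma~\ref{realization-lemma}(1), and then (\ref{east-equation}) for $k-1$, we find
$$
\begin{aligned}
F_k^{(2k-2)}T_k[1-k]&\cong\beta_{k-1}^{(2k-2)}d_kT_k[1-k]\\
&\cong\beta_{k-1}^{(2k-2)}T_{k-1}d_k[1-k]\\
&=V_{k-1}\beta_{k-1}d_k.
\end{aligned}
$$
Because $V_{k-1}$ is a tilting family, the Hom groups above are zero for $i\ne0$. For $i=0$ they are naturally isomorphic to $R\Omega_g(x,y)$, where $g=\beta_{k-1}d_k$. Lemma~\ref{gluing-lemma} and Proposition~\ref{operations-proposition}(3) now provide $V_k$ satisfying (\ref{east-equation}).

It remains to consider the face maps. Between $(\sE\bN)_k$ and $(\sE\bN)_{k-1}$ there is a string
$$
d_1\dashv s_1\dashv\cdots\dashv d_k\dashv\gamma_k
$$
of $2k-1$ adjunctions. We begin with $\alpha_k^{(2k-2)}V_{k-1}=V_k\gamma_k$ and apply Lemma~\ref{detection-lemma}(2) once for each adjunction. The result is $\alpha_k^{(-1)}V_k\cong V_{k-1}d_1$. Since $d_1\cong\alpha_k^{(1)}$ on $\calC_k$, this says that
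$$
d_1^{(-2)}V_k\cong V_{k-1}d_1\qquad\hbox{for all }k\ge1.
$$
The exponent does not depend on $k$, so Lemma~\ref{realization-lemma}(2) applies with $m=-1$.
\end{proof}

\begin{theorem}
\label{pattern-theorem}
Let $\bM$ be a marked poset, and let $w$ and $w'$ be words in $\sW,\sE,\sN,\sS$ with the same pattern. Then the bases of $w\bM$ and $w'\bM$ are derived equivalent over every commutative ring.
\end{theorem}

\begin{proof}
Let $w_0$ be the word with this pattern that uses only $\sW$ and $\sS$. We start from the realization of $\bM$ in itself and apply Propositions~\ref{row-proposition}, \ref{west-proposition} and \ref{east-proposition} one letter at a time. This realizes $w\bM$ in $w_0\bM$. The tilting family with $k=0$ shows that their bases are derived equivalent. The same holds for $w'\bM$.
\end{proof}

\section{Tamari lattices and moon polyominoes}

We first describe the posets that can be built from a single point. This is enough to prove Chapoton's conjecture. We then identify these posets with the cross-Tamari lattices.

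\subsection{Lattices of sequences}

For a partition $\lambda$ we let $\calY(\lambda)$ be the lattice of partitions contained in $\lambda$.

\begin{definition}
\label{sequence-definition}
Let $C_1\subseteq\cdots\subseteq C_r$ be non-empty finite intervals of integers, and let each index $i$ be labelled either \textit{north} or \textit{south}. We define $X$ to be the set of sequences $(x_1,\ldots,x_r)$ with $x_i\in C_i$ such that, whenever $i<m$ and $x_m\in C_i$, we have
$$
x_m\ge x_i\ \hbox{ if $i$ is north},\qquad x_m\le x_i\ \hbox{ if $i$ is south}.
$$
It is ordered componentwise.
\end{definition}

\begin{theorem}
\label{sequence-theorem}
Let $\lambda=(|C_r|-1,\ldots,|C_1|-1)$. Over every commutative ring, $X$ is derived equivalent to both $\calY(\lambda)$ and $\calY(\lambda)^\op$.
\end{theorem}

\begin{proof}
Given $x_1,\ldots,x_{m-1}$, let $A_m\subseteq C_m$ be the set of values for $x_m$ that the definition allows. Then $A_1=C_1$, and
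\begin{equation}
\label{available-equation}
A_{m+1}=(C_{m+1}-C_m)\cup
\begin{cases}
\{j\in A_m\mid j\ge x_m\}&\hbox{if $m$ is north,}\\
\{j\in A_m\mid j\le x_m\}&\hbox{if $m$ is south.}
\end{cases}
\end{equation}
Let $\bO$ be the marked poset with a one-point base and the empty chain, and put $C_0=\emptyset$. For $m=1,\ldots,r$ in turn, we adjoin the elements of $C_m-C_{m-1}$ to the ends of the chain using $\sW$ and $\sE$. We then apply $\sN$ or $\sS$ according to the label of $m$. By (\ref{available-equation}), the base of the resulting marked poset $w\bO$ is $X$. The pattern of $w$ depends only on the numbers $|C_i|$, so by Theorem~\ref{pattern-theorem} the same is true of the derived equivalence class of $X$.

If $C_i=\{0,\ldots,|C_i|-1\}$ and every index is north, then $X$ consists of the weakly increasing sequences with $x_i\in C_i$. This is $\calY(\lambda)$. Negating these intervals and making every index south gives $\calY(\lambda)^\op$.
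\end{proof}

\begin{corollary}[Chapoton's conjecture]
\label{Chapoton-corollary}
For every $n\ge1$ the lattices $\Tam_n$ and $\Dyck_n$ are derived equivalent over every commutative ring.
\end{corollary}

\begin{proof}
By the theorem of Huang and Tamari \cite{HT}, $\Tam_n$ is the set of sequences $(t_1,\ldots,t_n)$ with $l\le t_l\le n$, such that $l<j\le t_l$ implies $t_j\le t_l$, ordered componentwise. Necessarily $t_n=n$. Putting $x_i=t_{n-i}$ identifies $\Tam_n$ with the poset $X$ for which $r=n-1$, $C_i=\{n-i,\ldots,n\}$, and every index is north. Here $\lambda=(n-1,\ldots,2,1)$. A Dyck path is determined by the partition lying between it and the highest path, and this identifies $\Dyck_n$ with $\calY(\lambda)^\op$.
\end{proof}

The lattice $\Dyck_n$ is also the lattice of order ideals in the poset of positive roots of type $A_{n-1}$. The following is the type $A$ case of Chapoton's prediction that such lattices are fractionally Calabi--Yau \cite{Cha3}.

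\begin{corollary}
Let $R$ be a field. The Serre functor of $\perf(\Dyck_n)$ satisfies $\Serre^{2n+2}\cong[n(n-1)]$.
\end{corollary}

\begin{proof}
Rognerud \cite{Rog} proved this isomorphism for $\perf(\Tam_n)$, and linear equivalences commute with Serre functors.
\end{proof}

\subsection{Maximal fillings}

\begin{definition}
A \textit{moon polyomino} $D$ is a non-empty finite set of cells of the square grid in which every row and every column is an interval, and in which any two rows are nested when regarded as sets of column positions. Two cells of $D$ are \textit{incompatible} if one lies strictly north-east of the other and the rectangle they span is contained in $D$. A \textit{maximal filling} is a maximal set of pairwise compatible cells.

A \textit{flip} $\Phi\to\Phi'$ between maximal fillings replaces one cell $p$ by a cell $q$ strictly north-east of it. By maximality, $p$ and $q$ are incompatible. The \textit{cross-Tamari lattice} $\Tam(D)$ is the set of maximal fillings, with the order generated by flips \cite{BC}.
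\end{definition}

The shorter of the top and bottom rows of $D$ is contained in all the other rows. Removing such rows one at a time, we number the rows $1,\ldots,r+1$ so that their sets of columns satisfy $C_1\subseteq\cdots\subseteq C_{r+1}$. Each row $i\le r$ then lies either north of all later rows or south of all later rows, and we label $i$ accordingly. Let $X$ be the poset that Definition~\ref{sequence-definition} associates to $C_1,\ldots,C_r$ and these labels.

We write $(i,j)$ for the cell in row $i$ and column $j$. For $i<m$, the cells $(i,j)$ and $(m,j')$ are incompatible exactly when $j'\in C_i$ and either $i$ is north and $j'<j$, or $i$ is south and $j'>j$.

\begin{proposition}
\label{filling-proposition}
The posets $\Tam(D)$ and $X$ are isomorphic.
\end{proposition}

\begin{proof}
For $x\in X$ define $A_1,\ldots,A_{r+1}$ by (\ref{available-equation}). Let $\Phi(x)$ consist of the following cells:
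\begin{itemize}
\item in a north row $i$, the cells $(i,j)$ with $j\in A_i$ and $j\le x_i$;
\item in a south row $i$, the cells $(i,j)$ with $j\in A_i$ and $j\ge x_i$;
\item in row $r+1$, the cells $(r+1,j)$ with $j\in A_{r+1}$.
\end{itemize}
These cells are pairwise compatible. Column $j$ is occupied in the rows $i$ with $x_i=j$, and also in the last row $i$ for which $j\in A_i$. Thus
\begin{equation}
\label{column-equation}
\hbox{column $j$ contains }1+|\{i\mid x_i=j\}|\hbox{ cells of }\Phi(x).
\end{equation}
In particular, all the sets $\Phi(x)$ have the same size.

We claim that every set $\Psi$ of pairwise compatible cells is contained in some $\Phi(x)$. We choose the $x_i$ in turn, keeping the property that the cells of $\Psi$ in row $i$ lie in columns belonging to $A_i$. If row $i$ is north, let $x_i$ be the greatest column occupied by $\Psi$ in that row, or the least element of $A_i$ if there is none. If it is south, make the opposite choice. A column is discarded in (\ref{available-equation}) only if its cells in later rows are incompatible with a cell of $\Psi$ in row $i$, so the property is kept and the claim follows. Hence the $\Phi(x)$ are exactly the maximal fillings. We recover $x_i$ as the position of the easternmost cell of a north row, or the westernmost cell of a south row, so $x\mapsto\Phi(x)$ is a bijection.

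We now compare the orders. Rotating $D$ through a half turn exchanges north and south and reverses both the flips and the order on $X$. This will allow us to assume that a given row is north.

Suppose that $\Phi(x)\to\Phi(x')$ is a flip replacing $p$ by $q$. Let $m$ be the earlier of the two rows involved and $i$ the later. We may assume that $m$ is north, so $q$ lies in row $m$. The sequences agree before position $m$, so they have the same set $A_m$. Row $m$ gains one cell, so $x'_m$ is the successor of $x_m$ in $A_m$ and $q=(m,x'_m)$. Write $p=(i,j)$. Since $p$ and $q$ are incompatible, $j\in C_m$ and $j<x'_m$. Since $p\in\Phi(x)$, we also have $j\in A_m$ and $j\ge x_m$. Thus $j=x_m$. By (\ref{column-equation}), the multiset of entries of $x'$ is obtained from that of $x$ by replacing one $x_m$ by $x'_m$. The only other position where $x$ and $x'$ could differ is $i$, so they do not differ there. We conclude that $x<x'$.

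Conversely, suppose that $x'$ covers $x$ in $X$. Let $m$ be the southernmost row with $x_m\ne x'_m$, and let $y$ be obtained from $x$ by replacing $x_m$ with $x'_m$. We check that $y\in X$. If row $i$ lies south of row $m$ then $x_i=x'_i$, so the condition relating $i$ and $m$ holds for $y$ because it holds for $x'$. If row $i$ lies north of row $m$ there are two cases.
\begin{itemize}
\item If $i<m$ then $i$ is north. When $x'_m\in C_i$ we have $x'_m\ge x'_i\ge x_i$, as required.
\item If $i>m$ then $m$ is south. When $x_i\in C_m$ we have $x_i\le x_m<x'_m$, as required.
\end{itemize}
Thus $x<y\le x'$, and so $y=x'$.

We may now assume that $m$ is north. Replacing $x_m$ by an element of $A_m$ strictly between $x_m$ and $x'_m$ would give another element of $X$, so $x'_m$ is the successor of $x_m$ in $A_m$. It follows from (\ref{available-equation}) that for $i>m$ the set $A_i$ for $x'$ is the set $A_i$ for $x$ with $x_m$ omitted. Therefore $\Phi(x')$ is obtained from $\Phi(x)$ by adding $(m,x'_m)$ and removing the cells of column $x_m$ in later rows. The two fillings have the same size, so exactly one cell is removed. It lies strictly south-west of the new cell, and we have a flip.
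\end{proof}

Together with Theorem~\ref{sequence-theorem} this proves our main result.

\begin{theorem}
\label{moon-theorem}
Let $D$ be a moon polyomino with row lengths $m_1\le\cdots\le m_{r+1}$, and let $\lambda=(m_r-1,\ldots,m_1-1)$. Then $\Tam(D)$ is derived equivalent to $\calY(\lambda)$ over every commutative ring. In particular, moon polyominoes with the same row lengths have derived equivalent cross-Tamari lattices.
\end{theorem}

\begin{corollary}
Every cross-Tamari lattice, and in particular every lattice $\calY(\lambda)$, is derived equivalent to its opposite.
\end{corollary}

\begin{proof}
The half turn of $D$ has the same row lengths as $D$, and its lattice is $\Tam(D)^\op$.
\end{proof}

\begin{example}
Let $\nu$ be a lattice path. The $\nu$-Tamari lattice of Pr\'eville-Ratelle and Viennot \cite{PV} is the lattice of maximal fillings of the Ferrers shape formed by the lattice points weakly above $\nu$ in its bounding rectangle \cite{CPS}. The alt $\nu$-Tamari lattices arise in the same way from moon polyominoes obtained by permuting the columns of this shape \cite{CC,BC}, and this does not change the row lengths. Hence, for each $\nu$, all the alt $\nu$-Tamari lattices are derived equivalent, to each other and to the distributive lattice of paths weakly above $\nu$. For instance, each $m$-Tamari lattice is derived equivalent to the corresponding lattice of $m$-Dyck paths. Over a field, all these lattices for a given $\nu$ have the same Coxeter polynomial, this being a derived invariant.
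\end{example}

\end{document}
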